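\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{comments}{Comments}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lo}{\mathcal{L}_0}
\newcommand{\eps}{\varepsilon}
\newcommand{\wH}{\widetilde{H}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title[Multiplicity, {\L}ojasiewicz exponent and monodromy]{The multiplicity and the {\L}ojasiewicz exponent of a generic hypersurface singularity are topological}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S05, 32S25, 32S50, 32S55, 14B05}

\begin{document}

\begin{abstract}
Let $f$ be a singular holomorphic germ on $\C^n$ and let $\Lambda_k$ be the Lefschetz number of the $k$-th iterate of its monodromy. We prove the sharp inequality $|\Lambda_k-1|\leqslant(\ord f-1)(k-1)^{n-1}$ for $k\geqslant2$. It bounds the multiplicity from below by the embedded topological type. Consequently Zariski's multiplicity question, recently answered in the negative in general, has a positive answer in every dimension once \emph{one} of the two germs has multiplicity at least $3$ and a smooth or mildly singular tangent cone. Ordinary multiple points, and hence their {\L}ojasiewicz exponents, are recognized by their topology. For every isolated singularity that is not a Morse point, the numerator of $\Lo(f)+1$ divides the order of the semisimple part of the monodromy.
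\end{abstract}

\maketitle

\section{Introduction}

Let $0\neq f:(\C^n,0)\to(\C,0)$ be a holomorphic germ with a critical point at $0$. Its \emph{order} $\ord f$ is the degree of its initial form; for reduced $f$ this is the multiplicity of $V(f)=f^{-1}(0)$. When the critical point is isolated, $f$ also has a \emph{{\L}ojasiewicz exponent} $\Lo(f)$, the least $\theta$ for which
\[
|\nabla f(z)|\geqslant \mathrm{const}\cdot|z|^{\theta}\quad\text{near }0,\qquad \mathrm{const}>0 .
\]
Two reduced germs $f,g$ are \emph{topologically equivalent} if a homeomorphism germ of $(\C^n,0)$ carries $V(f)$ onto $V(g)$. Zariski \cite{Zar71} asked whether such germs have the same order. The same question for $\Lo$ goes back to Teissier \cite{Tei77}. It is recalled by Brzostowski, Krasi\'nski and Oleksik in \cite{BKO20}, where $\Lo$ is computed for generic surface singularities with a given Newton polyhedron.

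For plane curves both answers are positive. In higher dimension the order is constant in $\mu$-constant families, by Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP24}, and $\Lo$ is constant in $\mu$-constant deformations of quasihomogeneous germs, by Brzostowski \cite{Brz15}. For arbitrary pairs of germs, however, two recent preprints \cite{OAI1,OAI2} give counterexamples to Zariski's question, one of them in $\C^4$. So the problem is now to find the singularities whose topological type does determine these numbers.

A'Campo \cite{AC73,AC75} showed that the Lefschetz numbers $\Lambda_k$ of the iterated monodromy vanish for $0<k<\ord f$. This is a topological \emph{upper} bound for the order. It gives $\ord f=\ord g$ when the complements of \emph{both} projective tangent cones have non-zero Euler characteristic; see Sampaio \cite{Sam26} for recent results of this kind. It does not exclude that a very good germ $g$, even a Fermat polynomial, is equivalent to a germ of smaller order with a very degenerate tangent cone. For $n=3$ one can use the link, as was done for double points by Navarro Aznar \cite{Nav80} and for quasihomogeneous surfaces by Xu and Yau \cite{XY89}. For $n>3$, the results known to us that constrain only one of the two germs concern multiplicities at most two (see \cite[\S1]{FP24} and \cite{Sam26}).

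Here we supply a sharp \emph{lower} bound, valid for all germs, isolated or not. With A'Campo's bound it answers Zariski's question for every germ of order $m\geqslant3$ whose initial form lies in an explicit dense set, with no condition on the higher terms or on the second germ. It also shows that a germ topologically equivalent to an ordinary $m$-fold point is an ordinary $m$-fold point, so that its {\L}ojasiewicz exponent is $m-1$.

The proof uses the polar curves of a generic flag. They yield a chain complex that computes the homology of the Milnor fibre and is filtered by Teissier's polar quotients. That this is a filtration by subcomplexes was proved, in Morse-theoretic form, by Sigur{\dh}sson \cite{Sig25}. The action of the monodromy on its graded pieces is L\^e's carrousel \cite{Le75}; see also Tib\u{a}r \cite{Tib93}. We prove both facts in the form we need. What we add is a lower bound for the rank of the differential on each step of the filtration, and its use to bound traces and locate eigenvalues.

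\section{The main theorem}

Homology is taken with complex coefficients. Let $F$ be the Milnor fibre of $f$ at $0$ and $T$ the monodromy operator on its homology. For $k\geqslant1$ put
\[
\Lambda_k(f):=\sum_j(-1)^j\tr\bigl(T^k\,|\,H_j(F)\bigr),\qquad \tau_k(f):=\Lambda_k(f)-1 .
\]
Let $\mu^{(i)}(f)$ be the Milnor number, possibly infinite, of the restriction of $f$ to a generic $i$-dimensional linear subspace. Thus $\mu^{(0)}=1$, $\mu^{(1)}=\ord f-1$ and $\mu^{(n)}=\mu$.

Write $f=f_m+f_{m+1}+\cdots$ with $f_j$ homogeneous of degree $j$ and $m=\ord f$. The \emph{tangent cone} of $f$ is the hypersurface $\{f_m=0\}\subset\PP^{n-1}$, with its scheme structure. If it is smooth, $f$ is an \emph{ordinary $m$-fold point}. If it has only isolated singular points, we write $\delta(f)$ for the sum of their Milnor numbers. In that case an isolated singularity $f$ is called \emph{superisolated} if $f_{m+1}$ vanishes at none of these points \cite{Lue87}.

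\begin{theorem}\label{main}
Let $0\neq f:(\C^n,0)\to(\C,0)$ be holomorphic with $\ord f\geqslant2$. For all $k\geqslant2$ and $0\leqslant i\leqslant n$,
\begin{equation}\label{ineq}
|\tau_k(f)|\leqslant\mu^{(i)}(f)\,(k-1)^{n-i}.
\end{equation}
In particular,
\begin{equation}\label{lower}
\ord f\;\geqslant\;1+\frac{|\tau_k(f)|}{(k-1)^{n-1}},\qquad |\tau_k(f)|\leqslant(k-1)^n .
\end{equation}
For $k\geqslant3$, one has $|\tau_k(f)|=(k-1)^n$ if and only if $f$ is an ordinary $k$-fold point.
\end{theorem}

The numbers $\tau_k$ are topological invariants, and this gives our principal application.

\begin{theorem}\label{rigid}
Let $n\geqslant3$, and let $f,g$ be topologically equivalent reduced germs on $(\C^n,0)$ with $m:=\ord g\geqslant3$.
\begin{enumerate}
\item[(a)] If
\begin{equation}\label{cond}
\bigl|\chi(\{g_m=1\})-1\bigr|>(m-2)(m-1)^{n-1},
\end{equation}
then $\ord f=m$. Condition \eqref{cond} holds whenever the tangent cone of $g$ has only isolated singularities and $m\,\delta(g)<(m-1)^{n-1}$.
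\item[(b)] If $g$ is an ordinary $m$-fold point, then so is $f$, and $\Lo(f)=\Lo(g)=m-1$.
\item[(c)] If $g$ is superisolated and $1\leqslant\delta(g)\leqslant m-2$, then $f$ is superisolated of order $m$, $\delta(f)=\delta(g)$, and $\Lo(f)=\Lo(g)=m$.
\end{enumerate}
\end{theorem}

For an arbitrary isolated singularity, the same method ties the {\L}ojasiewicz exponent to the eigenvalues of $T$ on $\wH_{n-1}(F)$.

\begin{theorem}\label{loj}
Let $f$ be an isolated singularity and write $\Lo(f)+1=a/b$ with coprime positive integers $a,b$. There is $\lambda\in\C^*$ such that at least $a-b$ of the $a$ numbers $\lambda\zeta$, $\zeta^a=1$, are eigenvalues of the monodromy.

If $f$ is not a Morse point, then $\exp\bigl(2\pi i/(\Lo(f)+1)\bigr)$ is a quotient of two eigenvalues. Hence $a$ divides the order of the semisimple part of the monodromy.
\end{theorem}

\begin{comments}\leavevmode
\begin{enumerate}
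\item Inequality \eqref{ineq} is sharp for all $n$, $k$ and $i$. Take $f=z_1^{d_1}+\dots+z_i^{d_i}+z_{i+1}^k+\dots+z_n^k$, where the $d_j\geqslant2$ divide $k$. Then $T^k=\mathrm{id}$, so $|\tau_k|=\mu=(k-1)^{n-i}\prod(d_j-1)$, and $\mu^{(i)}=\prod(d_j-1)$.
\item In Theorem \ref{rigid}(a) neither germ needs to have an isolated singularity, and only the initial form of $g$ is constrained. Some quantitative hypothesis is necessary (see Concluding remarks).
\item Theorem \ref{loj} is sharp for $x^3+xy^3$. There $\Lo+1=9/2$, and the eigenvalues are $7$ of the ninth roots of unity.
\end{enumerate}
\end{comments}

If all eigenvalues of the monodromy of an isolated singularity are $d$-th roots of unity, then $|\tau_d|=\mu$. So Theorems \ref{main} and \ref{loj} give at once

\begin{corollary}
Let $f$ be an isolated singularity, not a Morse point, whose monodromy eigenvalues are all $d$-th roots of unity. Then $\Lo(f)=d/j-1$ for some positive integer $j$, and
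\[
\mu(f)\leqslant(\ord f-1)(d-1)^{n-1},\qquad\mu(f)\leqslant(d-1)^n .
\]
The last inequality is an equality only if $f$ is an ordinary $d$-fold point.
\end{corollary}

\section{Preliminaries}

We begin with two theorems on the monodromy. We also use freely that its eigenvalues are roots of unity.

\begin{theorem}[{\cite[Theorem 1.1]{DL02}, \cite{AC75}}]\label{DL}
The number $\Lambda_k(f)$ is the Euler characteristic of the variety
\[
\bigl\{\gamma\in\bigl(t\C[t]/(t^{k+1})\bigr)^n:\ f\circ\gamma\equiv t^k \bmod t^{k+1}\bigr\}.
\]
In particular it depends only on the $k$-jet of $f$. If $m=\ord f$, then $\Lambda_k(f)=0$ for $0<k<m$, and $\Lambda_m(f)=\chi(\{f_m=1\})$.
\end{theorem}

The set $\{f_m=1\}$ is an $m$-fold cover of the complement of the tangent cone. Suppose that $n\geqslant3$ and that the tangent cone has only isolated singularities. The usual formula for its Euler characteristic \cite[Ch.~5, \S4]{Dim92} then gives
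\begin{equation}\label{euler}
\tau_m(f)=(-1)^{n-1}\bigl((m-1)^n-m\,\delta(f)\bigr).
\end{equation}
For a smooth tangent cone this holds in every dimension, with $\delta(f)=0$.

\begin{theorem}[{\cite[Theorem 3.3, Remark 3.4]{Le73a}, \cite{AC73}}]\label{topinv}
Topologically equivalent reduced germs have the same numbers $\Lambda_k$, and their Milnor fibres have the same Euler characteristic. If one of them is smooth, so is the other.
\end{theorem}

The last assertion applies at all nearby points as well. Hence having an isolated singularity is a topological property, and $\mu$ is then a topological invariant.

For the rest of this section $f$ is an isolated singularity and $n\geqslant2$. Put
\[
\nabla'f:=(\partial_1f,\dots,\partial_{n-1}f),\qquad\Gamma:=\{\nabla'f=0\},\qquad f':=f|_{\{z_n=0\}} .
\]
The germ $\Gamma$ is the \emph{polar curve}. For a branch $\gamma$ of $\Gamma$ with a primitive parametrization, let
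\[
a_\gamma:=\ord(f\circ\gamma),\qquad b_\gamma:=\ord(z_n\circ\gamma),\qquad q_\gamma:=a_\gamma/b_\gamma .
\]
The $q_\gamma$ are the \emph{polar quotients} of $f$.

\begin{theorem}[{\cite{Tei73}, \cite{Tei77}}]\label{teissier}
For a generic linear form $z_n$, the germ $f'$ is an isolated singularity, $\Gamma$ is a reduced curve, and no branch of $\Gamma$ is tangent to $\{z_n=0\}$. Moreover,
\[
\sum_\gamma b_\gamma=\mu^{(n-1)},\qquad\sum_\gamma a_\gamma=\mu^{(n)}+\mu^{(n-1)},\qquad\max_\gamma q_\gamma=\Lo(f)+1 .
\]
\end{theorem}

Thus $b_\gamma$ is the multiplicity of $\gamma$, and $q_\gamma\geqslant\ord f\geqslant2$. We need the following metric form of this transversality.

\begin{lemma}\label{angle}
For a generic linear form $z_n$ there is $K>0$ such that, for $z$ near $0$,
\[
|z|\geqslant K|z_n|\quad\Longrightarrow\quad|\nabla f(z)|\leqslant K|\nabla'f(z)| .
\]
\end{lemma}

\begin{proof}
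Let $U$ be a small ball, and let $B\subset U\times\PP^{n-1}\times\check\PP^{n-1}$ be the closure of the graph of $z\mapsto([z],[df_z])$, $z\neq0$. It is irreducible of dimension $n$. Its fibre $E$ over $0\in U$ is projective of dimension at most $n-1$. So, for generic $z_n$, only finitely many points of $E$ lie over $[dz_n]\in\check\PP^{n-1}$.

If the lemma fails, there is a sequence $z^j\to0$ with $[df_{z^j}]\to[dz_n]$ and $[z^j]\to w$, where $w$ lies in $\{z_n=0\}$. Then $e=(0,w,[dz_n])\in E$. The fibre of $B\to\check\PP^{n-1}$ through $e$ has dimension at least $1$ at $e$ and meets $E$ in a finite set. It therefore contains a curve germ that projects to a branch of $\Gamma$ with tangent $w$. This contradicts Theorem \ref{teissier}.
\end{proof}

Finally we recall the standard description of the map $\Phi:=(z_n,f)$; see \cite{Le73b}, \cite{Le75} and \cite[Ch.~2 and 5]{Loo84}. Choose $0<\eta\ll\rho\ll1$, let $D\subset\C$ be the closed disc of radius $\eta$ about $0$, and put
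\[
X:=\{|z|\leqslant\rho\}\cap\Phi^{-1}(D\times D).
\]
We regard $\Phi$ as a map $X\to D\times D$ and write $(u,v)$ for the coordinates in the target. This map is proper, and its restriction to $X\cap\{|z|=\rho\}$ is a submersion. Its critical locus is $\Gamma$, so it is a locally trivial fibration off $\Delta:=\Phi(\Gamma)$. On the image of a branch $\gamma$ we have $|v|\asymp|u|^{q_\gamma}$; in particular $\Delta$ misses $D\times\partial D$. For $0<|v|\ll\eta$, the inclusion of $\Phi^{-1}(D\times\{v\})$ in the Milnor fibre $\{|z|\leqslant\rho,\ f=v\}$ is a homotopy equivalence.

Since $\Gamma$ is reduced, $z_n$ has only non-degenerate critical points on a slice $f=v\neq0$, and so does $f$ on a slice $z_n=u\neq0$. For small $v$ and $u$, the branch $\gamma$ carries $a_\gamma$ critical points in the first slice and $b_\gamma$ in the second. We shall often use the Picard--Lefschetz principle:

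\smallskip
\noindent(PL)\quad Let $D_1$ be a closed topological disc in a line $v=\mathrm{const}\neq0$ or $u=\mathrm{const}\neq0$, and let $D_0\subset D_1$ be a smaller disc or a point. Assume that $\Delta$ avoids $\partial D_1$ and $\partial D_0$, where the boundary of a point means the point itself. Then, up to homotopy, $\Phi^{-1}(D_1)$ is obtained from $\Phi^{-1}(D_0)$ by attaching one $(n-1)$-cell, a thimble, for each critical point over $D_1\setminus D_0$.

\section{The polar filtration of the Milnor fibre}

In this section $f$ is an isolated singularity of order $m$. Let $f^{(i)}$ be its restriction to $\C^i=\{z_{i+1}=\dots=z_n=0\}$. We choose linear coordinates so that $\mu(f^{(i)})=\mu^{(i)}(f)$, and so that $z_i$ is generic for $f^{(i)}$ in the sense of Theorem \ref{teissier} and Lemma \ref{angle} for each $i\geqslant2$.

For $i\geqslant2$ let $b_i(q)$ be the sum of the $b_\gamma$ over the polar branches of $f^{(i)}$ with $q_\gamma=q$. We declare $m$ to be the only polar quotient of $f^{(1)}$, with $b_1(m)=1$. Then, for $1\leqslant i\leqslant n$,
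\begin{equation}\label{sums}
\sum_qb_i(q)=\mu^{(i-1)},\qquad\sum_qq\,b_i(q)=\mu^{(i)}+\mu^{(i-1)} .
\end{equation}

Fix a radius $\rho$ so small that the preceding section applies to all the $f^{(i)}$. Put
\[
F_i(v):=\{z\in\C^i:\ |z|\leqslant\rho,\ f(z)=v\},\qquad F_i:=F_i(\eps),\qquad F_0=\varnothing,
\]
where $\eps>0$ is small. Define $C_0:=\C$ and $C_i:=H_{i-1}(F_i,F_{i-1})$ for $1\leqslant i\leqslant n$. As $F_i$ is homotopy equivalent to a bouquet of $(i-1)$-spheres, there are exact sequences
\begin{equation}\label{ses}
0\longrightarrow\wH_{i-1}(F_i)\longrightarrow C_i\longrightarrow\wH_{i-2}(F_{i-1})\longrightarrow0,
\end{equation}
with $\wH_{-1}(\varnothing)=C_0$. Splicing them we get a complex
\[
C_n\xrightarrow{\ \partial\ }C_{n-1}\xrightarrow{\ \partial\ }\cdots\xrightarrow{\ \partial\ }C_0,
\]
whose only homology is $\wH_{n-1}(F_n)$, in degree $n$.

Given a real $t\geqslant1$, choose $\theta>t$ so that no $f^{(i)}$ has a polar quotient in $(t,\theta]$. Put
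\[
A_i^\theta(v):=\{z\in F_i(v):\ |z_i|\leqslant|v|^{1/\theta}\},\qquad C_i^t:=H_{i-1}\bigl(A_i^\theta(\eps),F_{i-1}\bigr),\qquad C_0^t:=C_0 .
\]
For small $|v|$, the critical points of $z_i$ on $F_i(v)$ that lie in $A_i^\theta(v)$ are exactly those on the branches with $q_\gamma\leqslant t$. By (PL), the $C_i^t$ are therefore subspaces of $C_i$. They do not depend on $\theta$, they increase with $t$, and they equal $C_i$ for large $t$. We write $C_i^{<q}$ for $C_i^t$ with $t$ slightly less than $q$. Only finitely many values of $\theta$ will be needed, and $\eps$ is taken small enough for all of them.

As $v$ runs over the circle $|v|=\eps$, all these spaces form locally trivial fibrations, because the circles $|u|=|v|^{1/\theta}$ miss the discriminants. So the monodromy $T$ acts on $C_i$, preserves $C_i^t$ and commutes with $\partial$. By \eqref{ses}, its eigenvalues on $C_i$ are roots of unity.

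\begin{theorem}\label{complex}
Let $1\leqslant i\leqslant n$ and $t\geqslant1$.
\begin{enumerate}
\item[(i)] Let $q=a/b$, in lowest terms, be a polar quotient of $f^{(i)}$. Then $C_i^q/C_i^{<q}$ has dimension $q\,b_i(q)$, and it is a direct sum of $a$ subspaces that $T$ permutes in one cycle.
\item[(ii)] $\partial(C_i^t)\subset C_{i-1}^t$.
\item[(iii)] $\rk\bigl(\partial|_{C_i^t}\bigr)\geqslant\sum_{q\leqslant t}b_i(q)$.
\end{enumerate}
\end{theorem}

For $i=1$ this is clear: $F_1$ consists of $m$ points of modulus $\asymp\eps^{1/m}$, which $T$ permutes cyclically, and $\partial$ is the augmentation. For $i\geqslant2$ the statements concern only $f^{(i)}$. So it suffices to treat $i=n\geqslant2$, which we do in three lemmas. We write $A^\theta(v)$ for $A_n^\theta(v)$.

\begin{lemma}\label{cyclic}
Assertion \textup{(i)} holds for $i=n$.
\end{lemma}

\begin{proof}
Take $\theta<q<\theta'$ close to $q$. By (PL),
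\[
C_n^q/C_n^{<q}=H_{n-1}\bigl(A^{\theta'}(\eps),A^\theta(\eps)\bigr),
\]
and its dimension is $\sum_{q_\gamma=q}a_\gamma=q\,b_n(q)$.

For $|v|=\eps$, the function $w=u^a/v^b$ maps the annulus $R_v=\{\eps^{1/\theta}\leqslant|u|\leqslant\eps^{1/\theta'}\}$ onto an annulus $R$ that does not depend on $v$. It is an unramified covering of degree $a$. As $\eps\to0$, the radii of $R$ tend to $0$ and $\infty$. On each branch with $q_\gamma=q$, the function $z_n^a/f^b$ has a limit $c_\gamma\in\C^*$ at the origin. So, for all $v$ with $|v|=\eps$, the critical values of $z_n|_{F_n(v)}$ in $R_v$ are sent by $w$ into fixed small discs about the $c_\gamma$.

Choose a closed topological disc $G\subset R$ that contains these small discs in its interior and meets $\partial R$ exactly in an arc $I$ of the inner circle. Its preimage in $R_v$ consists of $a$ disjoint discs $G_1(v),\dots,G_a(v)$, with arcs $I_j(v)$ lying over $I$. The disc $\{|u|\leqslant\eps^{1/\theta'}\}$ deformation retracts onto
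\[
\{|u|\leqslant\eps^{1/\theta}\}\cup G_1(v)\cup\dots\cup G_a(v),
\]
and the interior of this set contains all the critical values in the disc. Lifting the retraction and using excision, we get
\[
H_{n-1}\bigl(A^{\theta'}(v),A^\theta(v)\bigr)=\bigoplus_{j=1}^aH_{n-1}\bigl(\Phi^{-1}(G_j(v)\times\{v\}),\,\Phi^{-1}(I_j(v)\times\{v\})\bigr).
\]
The boundaries of the $G_j(v)$ avoid $\Delta$, so this decomposition is locally constant in $v$. When $v$ makes one turn, each solution $u$ of $u^a=wv^b$ is multiplied by $e^{2\pi ib/a}$. Since $\gcd(a,b)=1$, the discs $G_j$ are permuted in one cycle.
\end{proof}

\begin{lemma}\label{sub}
Assertion \textup{(ii)} holds for $i=n$.
\end{lemma}

\begin{proof}
Choose $t<\theta<\theta'$ so that no $f^{(i)}$ has a polar quotient in $(t,\theta']$. Put $r:=\eps^{1/\theta}$ and $A:=A^\theta(\eps)$.

At a point of $A$ that is not critical for $z_n$, the shortest tangent vector to $F_n$ on which $dz_n$ takes the value $\xi$ has length $|\xi|\,|\nabla f|/|\nabla'f|$. These vectors define a connection for the map $z_n:A\to\{|u|\leqslant r\}$. We modify it outside $\{|z|\leqslant\rho/2\}$ to make it tangent to the sphere $|z|=\rho$. By Lemma \ref{angle}, every critical point in $A$ satisfies $|z|<Kr$. By the same lemma, in the part of $A$ where $Kr\leqslant|z|\leqslant\rho/2$, the lift of $\xi$ has length at most $K|\xi|$.

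Join the critical values in $\{|u|\leqslant r\}$ to $0$ by embedded paths in this disc, of length at most $2r$ and disjoint except at $0$. The thimbles over these paths form a basis of $C_n^t$. Each of them consists of a small disc near its critical point, extended by parallel transport along the path. A lifted path starts in $\{|z|<Kr\}$, and outside this ball its speed is at most $K$ times that of the base path. So it stays in $\{|z|\leqslant3Kr\}$, which for small $\eps$ lies inside $\{|z|<\rho/2\}$.

Also $3Kr\leqslant\eps^{1/\theta'}$ for small $\eps$. Hence the boundary of each thimble is a cycle in $A_{n-1}^{\theta'}(\eps)$, and its class in $C_{n-1}$ belongs to $C_{n-1}^t$.
\end{proof}

The next lemma is the key one. It is modelled on the bound, in terms of transversal Milnor numbers, for the lower Betti number of the Milnor fibre of a function with a one-dimensional critical locus \cite{Sie91}. The polar branches with $q_\gamma>t$ take the place of that critical locus.

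\begin{lemma}\label{rank}
Assertion \textup{(iii)} holds for $i=n$.
\end{lemma}

\begin{proof}
Put $r:=\eps^{1/\theta}$, $A:=A^\theta(\eps)$ and $N:=\sum_{q>t}b_n(q)$. There is an exact sequence
\[
C_n^t\xrightarrow{\ \partial\ }\wH_{n-2}(F_{n-1})\longrightarrow\wH_{n-2}(A)\longrightarrow0,
\]
whose middle term has dimension $\mu^{(n-1)}=\sum_qb_n(q)$. So we must prove that
\begin{equation}\label{goal}
\dim\wH_{n-2}(A)\leqslant N .
\end{equation}
We compare $A$ with the transverse slice $Y:=\Phi^{-1}(\{r\}\times D)$.

First, $Y$ is contractible. Indeed, $z_n:X\to D$ is a proper submersion. It remains a submersion on the faces $|z|=\rho$ and $|f|=\eta$ and on their intersection, because $\Phi$ and its restriction to the sphere are submersions there. So $Y$ is homeomorphic to $X\cap\{z_n=0\}$, which is a Milnor tube of $f'$ and hence contractible.

Fix $0<\eps_1<\eta$, independent of $\eps$, such that $\eps_1^{1/\theta}<\eta$ and $\Delta$ misses the set
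\[
\{(u,v):\ |u|=|v|^{1/\theta},\ 0<|v|\leqslant\eps_1\}.
\]
The function $f|_Y$ has $b_\gamma$ critical points on $\gamma$, and at these points $|f|\asymp r^{q_\gamma}=\eps^{q_\gamma/\theta}$. For small $\eps$, those with $q_\gamma\leqslant t$ satisfy $\eps<|f|<\eps_1$, and the other $N$ satisfy $|f|<\eps$. Choose a closed topological disc $Q$ in the annulus $\{\eps\leqslant|v|\leqslant\eps_1\}$ that has the point $\eps$ on its boundary and contains the critical values of the first kind in its interior. Put
\[
Y_\eps:=\Phi^{-1}(r,\eps),\qquad Y_Q:=\Phi^{-1}(\{r\}\times Q),\qquad Z:=\bigcup_{v\in Q}A^\theta(v).
\]
By (PL), the contractible space $Y$ is obtained from $Y_Q$ by attaching $N$ cells of dimension $n-1$. Hence $\dim\wH_{n-2}(Y_Q)=N$.

By the choice of $\eps_1$, the map $f:Z\to Q$ is a proper submersion, and it is a submersion on all faces and corners of $Z$. It is therefore a fibration over a disc, and $A\hookrightarrow Z$ is a homotopy equivalence. For $v\in Q$ we have $r\leqslant|v|^{1/\theta}$, so $Y_Q\subset Z$. We obtain a commutative diagram
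\[
\begin{array}{ccc}
\wH_{n-2}(Y_\eps)&\longrightarrow&\wH_{n-2}(A)\\[2pt]
\big\downarrow&&\big\downarrow\rlap{$\scriptstyle\cong$}\\[2pt]
\wH_{n-2}(Y_Q)&\longrightarrow&\wH_{n-2}(Z).
\end{array}
\]
The upper arrow is onto, because by (PL) the space $A$ is obtained from the regular fibre $Y_\eps$ by attaching $(n-1)$-cells. So the lower arrow is onto as well, and \eqref{goal} follows.
\end{proof}

Lemmas \ref{cyclic}--\ref{rank} prove Theorem \ref{complex}.

\section{Tangent cones with isolated singularities}

The next proposition is needed only for Theorem \ref{rigid}(c). It is essentially known (compare \cite{Lue87} and \cite{Mel00}), and we include a short proof.

\begin{proposition}\label{super}
Let $n\geqslant3$, and let $f$ be an isolated singularity of order $m$ whose tangent cone has only isolated singularities, with $\delta(f)\geqslant1$. Then $\mu(f)\geqslant(m-1)^n+\delta(f)$. Equality holds if and only if $f$ is superisolated, and then $\Lo(f)=m$.
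\end{proposition}

\begin{proof}
In generic coordinates $f'$ is an ordinary $m$-fold point, so $\mu^{(n-1)}=(m-1)^{n-1}$. By Theorem \ref{teissier},
\begin{equation}\label{excess}
\mu(f)-(m-1)^n=\sum_\gamma(q_\gamma-m)\,b_\gamma .
\end{equation}
Blow up the origin, and use the chart $z=(uy,u)$ with $y\in\C^{n-1}$. The strict transform of $\Gamma$ is given by the equations $u^{1-m}\partial_jf(uy,u)=0$, $j<n$. It meets $\{u=0\}$ in the finite critical scheme of $\bar f(y):=f_m(y,1)$. Hence the $b_\gamma$ of the branches with tangent $(p,1)$ add up to the Milnor number of $\bar f$ at $p$.

If $\bar f(p)\neq0$, these branches have $q_\gamma=m$. If $\bar f(p)=0$, they have $q_\gamma>m$, and $(p,1)$ is a singular point of the tangent cone. So the $b_\gamma$ with $q_\gamma>m$ add up to $\delta(f)$.

On a branch of the second kind write $f=cu^{q_\gamma}+\cdots$ with $c\neq0$. As $\nabla'f=0$ on $\Gamma$, we have $u\,df/du=\sum_jz_j\partial_jf$ along the branch. Euler's identity now gives
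\[
(q_\gamma-m)\,c\,u^{q_\gamma}+\cdots=u\frac{df}{du}-mf=f_{m+1}+2f_{m+2}+\dots=f_{m+1}(p,1)\,u^{m+1}+o(u^{m+1}).
\]
Thus $q_\gamma\geqslant m+1$, with equality if and only if $f_{m+1}(p,1)\neq0$. The assertions follow from \eqref{excess} and Theorem \ref{teissier}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to an isolated singularity. We may assume $\mu^{(i)}(f)<\infty$. Choose an $i$-dimensional subspace $\Pi$ with $\mu(f|_\Pi)=\mu^{(i)}(f)$, and an integer $M$ greater than $k$, $\ord f$ and $\mu^{(i)}(f)+1$. By Bertini's theorem, $\tilde f:=f+\sum c_jz_j^M$ is an isolated singularity for generic $c_j$. It has the same initial form as $f$, and $\tau_k(\tilde f)=\tau_k(f)$ by Theorem \ref{DL}. By semicontinuity and finite determinacy,
\[
\mu^{(i)}(\tilde f)\leqslant\mu(\tilde f|_\Pi)=\mu^{(i)}(f).
\]
So we may assume that $f$ is isolated, and use the complex $C_\bullet$.

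Since $\wH_{n-1}(F_n)$ is the only homology of $C_\bullet$,
\[
\tau_k(f)=-\sum_{j=0}^n(-1)^j\tr(T^k\,|\,C_j).
\]
Let $q=a/b>k$ be a polar quotient in lowest terms. Then $a>k$, so $a$ does not divide $k$. By Theorem \ref{complex}(i), $T^k$ fixes none of the $a$ summands of $C_j^q/C_j^{<q}$, and its trace on this space is zero. We may therefore replace $C_j$ by $C_j^k$ in the formula for $\tau_k(f)$.

By Theorem \ref{complex}(ii), $C_\bullet^k$ is a subcomplex. Let $\beta_j$ be the total dimension of the homology of its truncation
\[
0\longrightarrow C_j^k\longrightarrow C_{j-1}^k\longrightarrow\dots\longrightarrow C_0\longrightarrow0 .
\]
The alternating sum of traces can be computed on homology, and the eigenvalues of $T$ have modulus $1$. Hence
\begin{equation}\label{trace}
|\tau_k(f)|\leqslant\beta_n .
\end{equation}

For $j\geqslant1$ put
\[
c_j:=\dim C_j^k,\qquad r_j:=\rk\bigl(\partial|_{C_j^k}\bigr),\qquad B_j:=\sum_{q\leqslant k}b_j(q).
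\]
Then $\beta_0=1$ and
\begin{equation}\label{rec}
\beta_j=\beta_{j-1}+c_j-2r_j .
\end{equation}
The space $\partial(C_j^k)$ lies in the top homology of the $(j-1)$-st truncation, so $r_j\leqslant\beta_{j-1}$. Together with Theorem \ref{complex}(i) and (iii), this gives
\begin{equation}\label{chain}
c_j=\sum_{q\leqslant k}q\,b_j(q)\leqslant kB_j,\qquad B_j\leqslant r_j\leqslant\beta_{j-1}.
\end{equation}

We draw two conclusions from \eqref{rec} and \eqref{chain}. First, since $k\geqslant2$,
\begin{equation}\label{growth}
\beta_j\leqslant\beta_{j-1}+(k-2)r_j\leqslant(k-1)\beta_{j-1}.
\end{equation}
Second, since every polar quotient is at least $2$, formula \eqref{sums} gives
\[
\beta_j-\beta_{j-1}\leqslant c_j-2B_j=\sum_{q\leqslant k}(q-2)\,b_j(q)\leqslant\sum_q(q-2)\,b_j(q)=\mu^{(j)}-\mu^{(j-1)} .
\]
Summing over $j\leqslant i$ we get $\beta_i\leqslant\mu^{(i)}$. Now \eqref{trace} and \eqref{growth} yield
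\[
|\tau_k(f)|\leqslant\beta_n\leqslant(k-1)^{n-i}\beta_i\leqslant(k-1)^{n-i}\mu^{(i)} .
\]
This is \eqref{ineq}, and its cases $i=1$ and $i=0$ are \eqref{lower}.

It remains to treat equality. Let $k\geqslant3$ and $|\tau_k(f)|=(k-1)^n$. Then both inequalities in \eqref{growth} are equalities for every $j$, so
\[
r_j=\beta_{j-1}=(k-1)^{j-1},\qquad c_j=kr_j .
\]
By \eqref{chain}, $B_j=r_j$ and $f^{(j)}$ has no polar quotient less than $k$. Thus $b_j(k)=(k-1)^{j-1}$, and for $j=1$ this says that $\ord f=k$.

Suppose that $\mu^{(j-1)}=(k-1)^{j-1}$. By the first formula in \eqref{sums}, $k$ is the only polar quotient of $f^{(j)}$. By the second, $\mu^{(j)}=(k-1)^j$. By induction, $\mu(f)=(k-1)^n$.

In generic coordinates each $\partial_jf$ has order $k-1$, so the intersection multiplicity of the $\partial_jf$ is the product of their orders. This happens only if their initial forms $\partial_jf_k$ have no common zero in $\PP^{n-1}$. So $f$ is an ordinary $k$-fold point. The converse is \eqref{euler} with $\delta(f)=0$.
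\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Theorems \ref{DL} and \ref{topinv}, $f$ is singular and
\[
\tau_m(f)=\tau_m(g)=\chi(\{g_m=1\})-1 .
\]

(a) Since $m\geqslant3$, condition \eqref{cond} gives $|\tau_m(f)|>1$. Hence $\Lambda_m(f)\neq0$, and $\ord f\leqslant m$ by Theorem \ref{DL}. On the other hand, \eqref{lower} with $k=m$ gives $\ord f>m-1$. The last assertion of (a) follows from \eqref{euler}.

(b) Here $|\tau_m(f)|=(m-1)^n$, so $f$ is an ordinary $m$-fold point by Theorem \ref{main}. At such a point $|\nabla f(z)|\asymp|z|^{m-1}$.

(c) Put $\delta:=\delta(g)$. We have $m\delta\leqslant m(m-2)<(m-1)^{n-1}$, so $\ord f=m$ by (a). The germ $f$ is an isolated singularity. By Proposition \ref{super} applied to $g$,
\[
\mu(f)=\mu(g)=(m-1)^n+\delta<(m-1)^n+(m-1).
\]
All polar quotients of $f$ are at least $m$, so \eqref{sums} gives $\mu(f)\geqslant(m-1)\mu^{(n-1)}(f)$. Therefore $\mu^{(n-1)}(f)\leqslant(m-1)^{n-1}$.

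A generic hyperplane section of $f$ has order $m$. It is therefore an ordinary $m$-fold point, and the tangent cone of $f$ has only isolated singularities. Now \eqref{euler} gives $\delta(f)=\delta$, and Proposition \ref{super} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
The largest polar quotient of $f$ is $q=a/b$; this holds for $n=1$ too. Put $P:=C_n/C_n^{<q}$, so that $\dim P=q\,b_n(q)>0$. Let $P_0\subset P$ be the image of $\wH_{n-1}(F_n)=\ker\partial$. By \eqref{ses},
\[
P/P_0\cong\wH_{n-2}(F_{n-1})/\partial(C_n^{<q}).
\]
By Theorem \ref{complex}(iii) and \eqref{sums},
\begin{equation}\label{codim}
\dim P/P_0\leqslant b_n(q)=\frac ba\,\dim P .
\end{equation}

By Theorem \ref{complex}(i), the operators $T$ and $\zeta T$ on $P$ are conjugate whenever $\zeta^a=1$. So the eigenvalues on $P$ fill whole cosets of the group of $a$-th roots of unity, and their multiplicity is constant on each coset. If a number is not an eigenvalue on $\wH_{n-1}(F_n)$, its generalized eigenspace in $P$ injects into $P/P_0$. If each of the cosets contained more than $b$ such numbers, \eqref{codim} would fail. This proves the first assertion.

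If $f$ is not a Morse point, then $\Lo(f)>1$, and so $a-b>a/2$. The set $S$ of those $a$-th roots of unity $\zeta$ for which $\lambda\zeta$ is an eigenvalue then has more than $a/2$ elements, so it meets $e^{2\pi ib/a}S$. Thus the primitive $a$-th root of unity $e^{2\pi ib/a}$ is a quotient of two eigenvalues.
\end{proof}

\section{Concluding remarks}

1. Condition \eqref{cond} cannot be replaced by the mere non-vanishing of $\chi(\{g_m=1\})$, granting the example of \cite{OAI2}. That example consists of topologically equivalent isolated singularities $\varphi,\psi$ on $\C^4$, of orders $4$ and $5$. Up to rescaling the coordinates, the initial form of $\psi$ is $xyz(yz-x^2)$. Its Milnor fibre carries a free $\C^*$-action, so $\tau_5(\psi)=-1$.

By \cite{Sae89} we may assume that $\varphi$ and $\psi$ are topologically right equivalent, after conjugating the coefficients of one of them if necessary. Add $t_1^5+\dots+t_{n-4}^5$ to both, where $n\geqslant5$. We get equivalent germs of orders $4$ and $5$ on $\C^n$, and $|\tau_5|=4^{n-4}$ by the Thom--Sebastiani theorem. So for $m=5$ the bound $3\cdot4^{n-1}$ in \eqref{cond} is optimal up to a factor independent of $n$.

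\medskip
2. In high dimension the hypothesis of Theorem \ref{rigid}(a) is automatic for nodal tangent cones. By Varchenko \cite{Var83}, the number of nodes of a nodal hypersurface of degree $m$ in $\PP^{n-1}$ is at most the number of points of $\{1,\dots,m-1\}^{n-1}$ whose coordinate sum lies in a certain interval of length at most $m$. For fixed $m\geqslant3$ this number is $o\bigl((m-1)^{n-1}\bigr)$ as $n\to\infty$. Hence we obtain

\begin{corollary}
For each $m\geqslant3$ there is $n_0$ with the following property. If $n\geqslant n_0$ and $g$ is a germ on $\C^n$ of order $m$ whose tangent cone has only nodes as singularities, then every germ topologically equivalent to $g$ has order $m$.
\end{corollary}

\medskip
3. Theorem \ref{main} can also be used with $k\neq m$ or $i\neq1$. For example, let $g=z_1^m+z_2^k+\dots+z_n^k$, where $2\leqslant m<k$ and $m$ divides $k$. Then $\Lambda_m(g)=m\neq0$ and $|\tau_k(g)|=(m-1)(k-1)^{n-1}$. So every germ topologically equivalent to $g$ has order $m$.

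Next, if the Hessian of $f$ has corank $c$, then $\mu^{(n-c)}(f)=1$, and \eqref{ineq} becomes $|\tau_k(f)|\leqslant(k-1)^c$. This is a topological lower bound for the corank.

\medskip
4. Our results do not settle Zariski's question for arbitrary germs in $\C^3$. They also do not determine $\Lo$ from the topological type in general: outside the classes of Theorem \ref{rigid}(b) and (c), Theorem \ref{loj} only confines it to an explicit finite set.

\end{document}
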